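\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Macdonald polynomials and two-dimensional local rings]{Macdonald polynomials and algebraic knots via two-dimensional local rings}
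\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a sum of Gindikin-Karpelevich type to a split simple group and a curve in the spectrum of a two-dimensional regular local ring with finite residue field. For a node, we prove that this sum is the Harish-Chandra series of the Macdonald operators. For an arbitrary unibranch singularity, we prove that it yields the DAHA-Jones polynomials of the associated knot. This gives a counting interpretation of these polynomials for all reduced root systems and all colors.
\end{abstract}

\maketitle

\section{Introduction}

The spherical functions of a split $p$-adic group are Hall-Littlewood polynomials, whose parameter records the size of the residue field. Their asymptotics are given by the Gindikin-Karpelevich formula, which counts the points of a maximal unipotent subgroup according to their Iwasawa projection. The Macdonald polynomials $P_\lambda(x;q,t)$ have a second parameter, and Macdonald \cite{mac} asked for an object that would play the part of the group for them. Kapranov \cite{kapdaha} and Gaitsgory-Kazhdan \cite{gk} later found the double affine Hecke algebra (DAHA) in groups over two-dimensional local fields. In type $A$ there are geometric formulas for the polynomials themselves, in terms of Laumon spaces \cite{bfs} and of point counts on affine Springer fibers \cite{mellit}.

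The problem extends to knots. Cherednik \cite{chjones} and Cherednik-Danilenko \cite{cd} attached a {\em DAHA-Jones polynomial} in $q$ and $t$ to a root system, a dominant weight (the color) and an algebraic knot. In type $A$, such refined invariants are expected to count modules over the local ring of the singular curve \cite{ors,cp}; see \cite{maulik,kt} for results in this direction. For other root systems we know of no counting interpretation.

In this article we give one for all root systems and all colors. Let $G$ be a split simply connected simple group with maximal unipotent subgroup $N$. Let $R$ be a complete regular local ring of dimension two whose residue field $k$ has $t$ elements, say $R=k[[u,v]]$. An element of $N(R[1/uv])$ with coordinates $c_\alpha\in u^{-1}v^{-1}k[u^{-1},v^{-1}]$ determines, up to $G(R)$, a map from the punctured spectrum of $R$ to $G/N$. This map has an order of vanishing $\kappa_D(c)$, a sum of coroots, along each curve branch $D$. It also has a degree $d(c)\in\bZ_{\ge0}$, which measures its indeterminacy at the closed point. We study the series
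\beq\label{intro}
\cZ_R(D_1,\dots,D_s)=\sum_{c}\,(q/t^{h})^{d(c)}\prod_{j=1}^s t^{\htt\kappa_{D_j}(c)}X_j^{\kappa_{D_j}(c)},
\eeq
where $h$ is the dual Coxeter number of $G$ (full definitions are in \S\ref{defs}).

Our main theorem (theorem \ref{main}) says that for the two coordinate axes, \eqref{intro} is the normalized Harish-Chandra series of the Macdonald operators of the coroot system of $G$. One axis carries the variable $x$ and the other the spectral variable, so Macdonald's duality becomes the exchange of $u$ and $v$. The theorem also holds in mixed characteristic. For a single axis the sum is an infinite product. That case is a close relative of the affine Gindikin-Karpelevich formula \cite{bfk,bkp}; what is new begins with the second branch.

We then let one branch be an arbitrary singular curve, and prove that \eqref{intro} specializes to the symmetric polynomial whose principal evaluation is the DAHA-Jones polynomial of its knot (theorem \ref{knots}). In type $A$ our count differs from the one conjectured in \cite{cp}, and we make no claim about that conjecture.

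Both theorems are proved by blowing up the closed point. This gives a recursion for \eqref{intro}, which we match with a formal version of Cherednik's Macdonald-Mehta identity \cite{chmm}. Comparing two blow-up identities is the strategy used by Maulik \cite{maulik} for the HOMFLY polynomial. Counting $G$-bundles on a blow-up by means of flags along the exceptional curve goes back to Kapranov \cite{kapell}.

The series is defined in \S\ref{defs} and the recursion is proved in \S\ref{blow}. The facts we need about Macdonald polynomials are in \S\ref{hc}. The two theorems are proved in \S\S\ref{mainsec}-\ref{knotsec}, and \S\ref{compl} discusses convergence and works out the trefoil.

\section{Definitions}\label{defs}

Let $\Sigma$ be a reduced irreducible root system with positive roots $\Sigma_+$, simple roots $\alpha_i$ and Weyl group $W$. Let $Q\subset P$ be its root and weight lattices, $Q^+=\sum\bZ_{\geq0}\alpha_i$, and $P^+$ the set of dominant weights. We write $\lambda^2=(\lambda,\lambda)$ and normalize the form so that $\alpha^2=2$ for short roots. Put $\alpha^\vee=2\alpha/\alpha^2$ and $q_\alpha=q^{\alpha^2/2}$. The height function and the integer $h$ are given by
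\beq\label{heights}
\sum_{\alpha\in\Sigma_+}(\mu,\alpha^\vee)=2\htt\mu,\qquad \sum_{\alpha\in\Sigma_+}(\mu,\alpha^\vee)^2=h\mu^2 .
\eeq

The letters $X,Y,\La,C$ denote systems of formal exponentials. A power series in $X$ is a series in the $X^\beta$ with $\beta\in Q^+$, and $[X^\beta]$ extracts a coefficient. We set $\tilde X^\beta:=t^{\htt\beta}X^\beta$. With $(z;q)_\infty=\prod_{n\ge0}(1-zq^n)$, define
$$
\Delta(X):=\prod_{\alpha\in\Sigma_+}\frac{(X^\alpha;q_\alpha)_\infty}{(tX^\alpha;q_\alpha)_\infty},\qquad
\Psi(X):=\prod_{\alpha\in\Sigma_+}\frac{(t^{-1}q_\alpha X^\alpha;q_\alpha)_\infty}{(q_\alpha X^\alpha;q_\alpha)_\infty}.
$$
By the $q$-binomial theorem, $\Delta^{\pm1}$ and $\Psi^{\pm1}$ are power series over the ring $\mathbb A:=\bZ[t^{\pm1},q,(1-q^n)^{-1}:n\geq1]$.

\subsection{}
Let $G$ be the simply connected Chevalley group whose system of {\em coroots} is $\Sigma$, with opposite Borel subgroups $B=TN$ and $B^-=TN^-$. The cocharacter lattice of $T$ is $Q$. Let $e_\alpha:\mathbb G_a\to N$ be the root subgroup with coroot $\alpha\in\Sigma_+$, so that $z^\mu e_\alpha(c)z^{-\mu}=e_\alpha(z^{(\mu,\alpha^\vee)}c)$. Ordering these subgroups by increasing height of their roots gives a central filtration of $N$ with quotients $\mathbb G_a$. Let $v_i$ be a highest weight generator of the $i$th fundamental Weyl module $V_i$. Then $g\mapsto(gv_i)_i$ embeds $G/N$ as a closed subscheme of $\prod_i(V_i\setminus0)$.

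Let $F$ be a discretely valued field with valuation ring $\cO$ and uniformizer $\varpi$. For $g\in G(F)$, define $\kappa(g),\kappa^-(g)\in Q$ by
$$g\in G(\cO)\varpi^{\kappa(g)}N(F),\qquad g\in G(\cO)\varpi^{\kappa^-(g)}N^-(F).$$
Thus $\kappa$ is a function on $(G/N)(F)$, and the coefficient of $\alpha_i$ in $\kappa(g)$ is the least valuation of a coordinate of $gv_i$. Suppose $F$ is a local field whose residue field has $t$ elements, and give $N(\cO)$ volume $1$. The Gindikin-Karpelevich formula \cite{langlands} states that
\beq\label{GK}
\int_{N(F)}t^{-\htt\kappa^-(n)}\,Y^{\kappa^-(n)}\,dn=\prod_{\alpha\in\Sigma_+}\frac{1-t^{-1}Y^\alpha}{1-Y^\alpha}.
\eeq
Here $\kappa^-(n)\in Q^+$, and $\kappa^-(n)=0$ exactly when $n\in N(\cO)$.

\subsection{}
Let $\cN$ be a sheaf of groups on a space $V$, with a finite central filtration whose quotients $\cL_j$ satisfy $H^2(V,\cL_j)=0$. The automorphism group of an $\cN$-torsor $b$ inherits a filtration, and by centrality $\gr_j\Aut(b)\subset H^0(V,\cL_j)$. We give $b$ the weight
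$$\wt(b):=\prod_j\,[H^0(V,\cL_j):\gr_j\Aut(b)].$$
The trivial torsor has weight $1$. Until theorem \ref{main} is proved, weights and sums over torsors take values in $[0,\infty]$, and $\phi$ denotes any function with such values. We will use the elementary formula
\beq\label{index}
[A:A']=\prod_j\,[\gr_jA:\gr_jA'],
\eeq
valid for a subgroup $A'$ of a group $A$ with a finite normal filtration.

\begin{lemma}\label{step}
Let $\cL$ be the last term of the filtration of $\cN$. Every $\cN/\cL$-torsor $\bar b$ has a lift $b_0$ to an $\cN$-torsor, and
$$\sum_{b\in H^1(V,\cN)}\wt(b)\phi(b)=\sum_{\bar b\in H^1(V,\cN/\cL)}\wt(\bar b)\sum_{c\in H^1(V,\cL)}\phi(b_0+c).$$
\end{lemma}
\pf
We use the cohomology sequence of a central extension. Lifts exist since $H^2(V,\cL)=0$, and their classes form one orbit of $H^1(V,\cL)$. The stabilizer of a class $b$ is isomorphic to the cokernel of $\Aut(b)\to\Aut(\bar b)$. By \eqref{index}, its order multiplied by $\wt(\bar b)$ is $\wt(b)$. \qed

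\subsection{}
Let $(R,\mathfrak m)$ be a complete regular local ring of dimension two whose residue field $k$ has $t$ elements, and let $U=\Spec R\setminus\{\mathfrak m\}$. Every $G$-torsor defined outside finitely many closed points of a regular two-dimensional scheme extends uniquely over them \cite[Th\'eor\`eme 6.13]{cts}. Over $R$, all $G$-torsors are trivial by Lang's theorem and Hensel's lemma. Since $G(U)=G(R)$, it follows that
$$H^1(U,N)=G(R)\backslash(G/N)(U).$$
The torsor $a$ attached to $f:U\to G/N$ is the sheaf of lifts of $f$ to $G$.

A {\em branch} $D$ is an integral curve in $\Spec R$ whose normalization, a complete discrete valuation ring $\cO_D$, has residue field $k$. Its multiplicity is the valuation of $\mathfrak m\cO_D$. Let $\kappa_D(a)$ be the value of $\kappa$ at the restriction of $f$ to the fraction field of $\cO_D$. Let $\mu(a)$ be the value of $\kappa$ at the restriction of $f$ to the fraction field of $R$, with its $\mathfrak m$-adic valuation. The coordinates of $fv_i$ lie in $R$, so $\kappa_D(a)$ and $\mu(a)$ belong to $Q^+$. If $\mu(a)=0$, then $f$ extends to $\Spec R$ and $a$ is trivial.

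Let $\hat S$ be the blow-up of $\Spec R$ at $\mathfrak m$, with exceptional curve $E\cong\mathbb P^1_k$. For a closed point $p\in E$, let $R_p$ be the completed local ring of $\hat S$ at $p$, and $U_p$ its punctured spectrum. If $u$ is a local equation of $E$, then $fu^{-\mu(a)}$ is regular at the generic point of $E$. It therefore defines a class $a_p\in H^1(U_p,N)$, which is trivial for almost all $p$. Changing $u$ changes $a_p$ by the action of $T(R_p)$, and this affects none of our invariants.

Define $d(a)\in\bZ_{\ge0}$ to be zero for trivial $a$, and in general by
\beq\label{degree}
d(a)=\tfrac12\,\mu(a)^2+\sum_{p}\deg(p)\,d(a_p).
\eeq
The recursion ends, because the ideal generated by the coordinates of $fv_i$ becomes invertible after finitely many blow-ups of closed points \cite[\S26]{lipman}. The strict transform $\hat D$ of a branch $D$ of multiplicity $m$ is a branch of $R_p$ for one $k$-rational point $p$, and
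\beq\label{kappa}
\kappa_D(a)=m\,\mu(a)+\kappa_{\hat D}(a_p).
\eeq

\begin{definition}\label{Zdef}
For branches $D_1,\dots,D_s$, put
$$\cZ_R(D_1,\dots,D_s;X_1,\dots,X_s):=\sum_{a\in H^1(U,N)}\wt(a)\,(q/t^h)^{d(a)}\prod_{j=1}^s\tilde X_j^{\kappa_{D_j}(a)} .$$
\end{definition}

Suppose $\mathfrak m=(u,v)$, and let each $c_\alpha$ run over representatives in $R[1/uv]$ of the classes in $H^1(U,\cO_U)$. By repeated use of lemma \ref{step}, exactly $\wt(a)$ of the cocycles $\prod_\alpha e_\alpha(c_\alpha)$ represent $a$. So definition \ref{Zdef} agrees with \eqref{intro}.

\section{The blow-up recursion}\label{blow}

This section is devoted to the following proposition.

\begin{proposition}\label{recursion}
Let $D_1,\dots,D_s$ be branches of multiplicities $m_1,\dots,m_s$. For a closed point $p\in E$, let $\cZ_p$ be the series $\cZ_{R_p}$ of the branch $E$ and of those $\hat D_j$ which pass through $p$. Here $E$ carries the variable $Y^{\deg p}$, $\hat D_j$ carries $X_j$, and $q$ is replaced by $q^{\deg p}$. Then
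$$
\cZ_R(D_1,\dots,D_s)=\sum_{\mu\in Q^+}q^{\mu^2/2}\,t^{-2\htt\mu}\prod_j\tilde X_j^{m_j\mu}\;[Y^\mu]\Big(\prod_{\alpha\in\Sigma_+}\frac{1-Y^\alpha}{1-tY^\alpha}\prod_{p}\cZ_p\Big).
$$
\end{proposition}

\subsection{}
We begin with a local computation. Let $L$ be a regular branch with function field $F$, and let $N^L$ be the subsheaf of $N$ on $U$ of sections that are trivial on $L$. Its graded pieces are $\cO_U(-L)$. An $N^L$-torsor is a pair $(a,g)$, where $a$ is an $N$-torsor and $g\in a(F)$. The set $a(F)$ is a principal homogeneous space under $N(F)$, and so it carries a measure $dg$.

\begin{lemma}\label{haar}
$\displaystyle\sum_{b\in H^1(U,N^L)}\wt(b)\phi(b)=\sum_{a\in H^1(U,N)}\wt(a)\int_{a(F)}\phi(a,g)\,dg.$
\end{lemma}
\pf
We prove this for the quotients of $N$ by the terms of its filtration, by induction on the dimension. Apply lemma \ref{step} to the left side. Let $\bar b=(\bar a,\bar g)$, and choose a lift $b_0=(a_0,g_0)$. There is an exact sequence
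$$0\to F/\cO_L\to H^1(U,\cO_U(-L))\to H^1(U,\cO_U)\to0.$$
Hence the inner sum in lemma \ref{step} equals $\sum_{c\in H^1(U,\cO_U)}\int\phi(a_0+c,g)\,dg$. The integral is over the points $g$ above $\bar g$; these form a principal homogeneous space under $F$, and $\cO_L$ has volume $1$. By the induction hypothesis, the sum over $\bar b$ becomes a sum over $\bar a$ and an integral over $\bar g$. Fubini's theorem and lemma \ref{step}, now applied to the torsors $a$, give the right side. \qed

Fix $a$ and put $\kappa=\kappa_L(a)$. After translating $f$ by $G(R)$, the points of $a(F)$ are the elements $g=n\varpi^\kappa$ with $n\in N(F)$. We have $dg=t^{2\htt\kappa}dn$ and $\kappa^-(g)=\kappa+\kappa^-(n)$. So \eqref{GK} gives
\beq\label{localint}
\int_{a(F)}t^{-\htt\kappa^-(g)}\,Y^{\kappa^-(g)}\,dg=\tilde Y^{\kappa}\prod_{\alpha\in\Sigma_+}\frac{1-t^{-1}Y^\alpha}{1-Y^\alpha}.
\eeq
Call $g$ {\em transversal} if the flags $gB$ and $gB^-$ remain opposite at the closed point of $L$. This means $n\in N(\cO_L)$, so the transversal points contribute exactly $\tilde Y^\kappa$ to \eqref{localint}.

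\subsection{}
Let $\xi$ be the generic point of $E$, and let $V=U\cup\{\xi\}$ be the set of non-closed points of $\hat S$. Torsors and cohomology on $V$ are the direct limits of those on the complements of finite sets of closed points. The scheme $\hat S$ is covered by two affine charts, so $H^2(\hat S,\cL)=0$ for a line bundle $\cL$. Local cohomology then gives $H^0(V,\cL)=H^0(\hat S,\cL)$, $H^2(V,\cL)=0$, and an exact sequence
\beq\label{cousin}
0\to H^1(\hat S,\cL)\to H^1(V,\cL)\to\bigoplus_pH^1(U_p,\cL)\to0 .
\eeq

Fix $\mu\in Q^+$. Let $\cN$ be the group scheme on $\hat S$ whose sections are the products $\prod e_\alpha(c_\alpha)$, with $c_\alpha$ a section of
$$\cL_\alpha:=\cO_{\hat S}\big(((\mu,\alpha^\vee)-1)E\big).$$
It equals $N$ on $U$, and near $E$ it is $u^{-\mu}N^Eu^{\mu}$. An $\cN$-torsor $b$ on $V$ thus gives $N^E$-torsors $b_p$ on the $U_p$, almost all trivial. By an {\em extension} of an $N$-torsor $a$ on $U$ we mean an $\cN$-torsor on $V$ whose restriction to $U$ is identified with $a$. Equivalently, it is a coset $g\cN_\xi$ in the generic stalk of $a$.

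\begin{lemma}\label{global}
Let $\phi$ be a function of families $(b_p)$ with almost all members trivial. Then
$$\sum_{a}\wt(a)\sum_{b\text{ extends }a}\phi((b_p))=t^{h\mu^2/2-3\htt\mu+|\Sigma_+|}\sum_{(b_p)}\phi((b_p))\prod_p\wt(b_p).$$
\end{lemma}
\pf
The group $\Aut(a)$ acts on the extensions of $a$. The orbits are the classes $b\in H^1(V,\cN)$ restricting to $a$, and the stabilizers are the groups $\Aut(b)$. By \eqref{index},
$$\wt(a)\,[\Aut(a):\Aut(b)]=\wt(b)\prod_\alpha[R:H^0(\hat S,\cL_\alpha)].$$
So the left side is $\prod_\alpha[R:H^0(\hat S,\cL_\alpha)]$ times $\sum_b\wt(b)\phi((b_p))$. Next we claim that
$$\sum_b\wt(b)\phi((b_p))=\prod_\alpha|H^1(\hat S,\cL_\alpha)|\sum_{(b_p)}\phi((b_p))\prod_p\wt(b_p).$$
We use induction along the filtration. By \eqref{cousin}, the inner sum in lemma \ref{step} is $|H^1(\hat S,\cL)|$ times the sum of $\phi((b_{0,p}+c_p))$ over $(c_p)\in\bigoplus_pH^1(U_p,\cL)$. The latter sum depends only on the family $(\bar b_p)$. Applying the induction hypothesis to it, and then lemma \ref{step} at each $p$, proves the claim.

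Finally, we have $[R:H^0(\hat S,\cO(jE))]\cdot|H^1(\hat S,\cO(jE))|=t^{j(j-1)/2}$ for all $j\in\bZ$. Indeed this holds for $j=0$, and $\cO(jE)/\cO((j-1)E)=\cO_E(-j)$ has Euler characteristic $1-j$. Put $j=(\mu,\alpha^\vee)-1$, and sum the exponents over $\alpha$ using \eqref{heights}. \qed

\subsection{}
We now single out certain extensions by conditions on the $b_p$. Let $b=g\cN_\xi$ be an extension of the torsor of lifts of $f$. Let $\cP$ be the $G$-torsor on $\hat S$ which is trivial on $U$ and has stalk $gu^{-\mu}G(\cO_{\hat S,\xi})$ at $\xi$. The section $gu^{-\mu}$ restricts to a generic section of $\cP|_E$ that depends only on $b$ and $u$. It defines reductions of $\cP|_E$ to $B$ and to $B^-$. These are independent of $u$, and they extend over all of $E$ because flag varieties are proper.

Fix a point $\infty\in E(k)$. Call $b$ {\em admissible} if the $B^-$-reduction has degree zero and the two reductions are opposite at $\infty$. Write $b_p$ as a pair, as in lemma \ref{haar}, and let $g_p$ be its second member. A lowest weight vector, of weight $\chi$, gives a rational map from $\cO(\langle\chi,\mu\rangle E)|_E$ to the associated vector bundle. Its order at $p$ is $\langle\chi,\kappa^-(g_p)\rangle$. Since $E\cdot E=-1$, the extension $b$ is admissible if and only if
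\beq\label{adm}
\sum_p\deg(p)\,\kappa^-(g_p)=\mu\quad\text{and}\quad g_\infty\text{ is transversal}.
\eeq

\begin{lemma}\label{count}
The torsor $a$ has $t^{|\Sigma_+|}$ admissible extensions if $\mu(a)=\mu$, and none otherwise. For an admissible extension, $b_p=(a_p,g_p)$ with $a_p$ as in \S\ref{defs}.
\end{lemma}
\pf
Let $b$ be admissible. A $B^-$-torsor of degree zero on $\mathbb P^1_k$ is trivial, so $\cP|_E$ is trivial. Since $H^1(E,\cO_E(j))=0$ for $j\ge1$, a trivialization lifts to all infinitesimal neighborhoods of $E$. By Grothendieck's existence theorem it lifts to $\hat S$. On $U$ it differs from the given trivialization by an element of $G(U)=G(R)$. Hence $gu^{-\mu}\in G(\cO_{\hat S,\xi})$. This shows that $\mu(a)=\mu$, and it proves the last assertion.

Conversely let $\mu(a)=\mu$, and let $\bar f\in(G/N)(k(E))$ be the restriction of $fu^{-\mu}$. Extensions with $gu^{-\mu}\in G(\cO_{\hat S,\xi})$ correspond to lifts $\bar g\in G(k(E))$ of $\bar f$. These correspond in turn to the maps $\bar gB^-:E\to G/B^-$ that are generically opposite to $\bar fB$. Such an extension is admissible when the map is constant and opposite to $\bar fB$ at $\infty$. There are $|N(k)|$ constant maps that are opposite at $\infty$, and each of them is generically opposite. \qed

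\vspace{1.5mm}
\noindent{\em Proof of proposition \ref{recursion}:}
Fix $\mu$ and a function $\phi$ of the family $(a_p)$. Multiply $\phi$ by the indicator function of \eqref{adm}, and apply lemmas \ref{global} and \ref{count}. Then apply lemma \ref{haar} at each $p$, and evaluate the integrals by \eqref{localint}. The first condition in \eqref{adm} is imposed by the operation $t^{\htt\mu}[Y^\mu]$. The product on the right of \eqref{localint} occurs once for each $p\ne\infty$, with $t$ and $Y$ raised to the power $\deg p$. Since
\beq\label{zeta}
\prod_{p\ne\infty}(1-z^{\deg p})=1-tz,
\eeq
we obtain
\begin{multline*}
\sum_{\mu(a)=\mu}\wt(a)\phi((a_p))=t^{h\mu^2/2-2\htt\mu}\\
\times[Y^\mu]\prod_{\alpha}\frac{1-Y^\alpha}{1-tY^\alpha}\sum_{(a_p)}\phi((a_p))\prod_p\wt(a_p)\,\tilde Y^{\deg(p)\kappa_E(a_p)}.
\end{multline*}
The proposition follows from this, \eqref{degree} and \eqref{kappa}. \qed

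\section{Harish-Chandra series}\label{hc}

\subsection{}
In this section $q$ and $t$ are indeterminates. Let $\bK=\mathbb Q(q^{1/e},t^{1/2})$, where the positive integer $e$ satisfies $e(P,P)\subset2\bZ$. The group algebra $\bK[P]$ has basis $x^\eta$; we set $X^\eta=x^{-\eta}$ and $T_\omega x^\eta=q^{(\omega,\eta)}x^\eta$. For $\lambda\in P$, let $\La_\lambda$ be the point
$$\La_\lambda^\eta:=q^{-(\lambda,\eta)}\,t^{-\htt\eta}\qquad(\eta\in P).$$
The points $\La_\lambda$ with $\lambda\in P^+$ are Zariski dense.

The Macdonald polynomials $P_\lambda\in\bK[P]^W$ are unitriangular with respect to the orbit sums $m_\lambda$, and are orthogonal for
$$\langle f,g\rangle=|W|^{-1}[x^0]\,f(x)g(x^{-1})\Delta(x)\Delta(x^{-1}).$$
This pairing takes values in $\mathbb Q((t^{1/2}))((q^{1/e}))$, which we equip with the $q$-adic valuation. We recall the following results of Macdonald and Cherednik \cite{mac,macbook,chmm,chbook}.

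\vspace{1.5mm}
\noindent(M1) The coefficients of $P_\lambda$ are regular at $q=0$.

\noindent(M2) $P_\lambda$ is an eigenfunction of $M=\sum_\omega A_\omega(T_\omega-1)$, where $\omega$ runs over the short roots (all roots if $\Sigma$ is simply laced) and
$$A_\omega=\prod_{\alpha\in\Sigma,\;(\omega,\alpha)>0}\ \prod_{j=0}^{(\omega,\alpha^\vee)-1}\frac{1-tq_\alpha^jx^\alpha}{t^{1/2}(1-q_\alpha^jx^\alpha)}.$$
The eigenvalue is $\varepsilon(\La_\lambda)$, where $\varepsilon(\La)=\sum_\omega(\La^{\omega}-t^{\htt\omega})=\varepsilon(\La^{-1})$.

\noindent(M3) For each $\pi\in P^+$ there is a finite sum $\sum_{\omega\in\pi-Q^+}a_\omega T_\omega$, with the $a_\omega$ power series in $X$, which multiplies each $P_\lambda$ by $m_\pi(\La_\lambda^{-1})$.

\noindent(M4) Let $\theta=\sum_{\eta\in P}q^{\eta^2/2}x^\eta$. The norm formula, the evaluation formula and the Macdonald-Mehta identity read
$$\langle P_\nu,P_\nu\rangle=\frac{\Delta(\La_\nu^{-1})}{\Psi(\La_\nu^{-1})},\qquad P_\nu(\La_0)=t^{-\htt\nu}\,\frac{\Delta(\La_\nu^{-1})}{\Delta(\La_0^{-1})},$$
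$$\langle\theta P_\lambda,P_\nu\rangle=q^{(\lambda^2+\nu^2)/2}\,t^{\htt(\lambda+\nu)}\,P_\lambda(\La_\nu)P_\nu(\La_0)\,\Delta(\La_0^{-1}).$$

\subsection{}
Each $A_\omega$ is a power series in $X$ with constant term $t^{\htt\omega}$. Put
$$M(\La):=\sum_\omega A_\omega(\tilde\La^{-\omega}T_\omega-1),$$
so that $M(\La_\lambda)=x^{-\lambda}Mx^\lambda$. The {\em Harish-Chandra series} (see \cite{ls,stokman}) is the solution
$$\Phi(X,\La)=\sum_{\beta\in Q^+}\Gamma_\beta(\La)X^\beta,\qquad\Gamma_0=1,$$
of $M(\La)\Phi=\varepsilon(\La)\Phi$. This equation determines the rational functions $\Gamma_\beta$ recursively. At step $\beta\neq0$ one divides by a Laurent polynomial whose values at $\La_\eta$ and $\La_\eta^{-1}$ are $\varepsilon(\La_\eta)-\varepsilon(\La_{\eta-\beta})$ and $\varepsilon(\La_\eta)-\varepsilon(\La_{\eta+\beta})$. These values are nonzero, since $\partial_q\partial_t\,\varepsilon(\La_\eta)$ at $q=t=1$ equals $\sum_\omega(\omega,\eta)\htt\omega$, a fixed positive multiple of $\htt\eta$. Hence $\Gamma_\beta$ is regular at all the points $\La_\eta^{\pm1}$, and
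\beq\label{PPhi}
P_\lambda=x^\lambda\,\Phi(X,\La_\lambda)\qquad(\lambda\in P^+).
\eeq

Moreover $\Gamma_\beta$ is regular at $\La=0$, as a function of the coordinates $\La^{\alpha_i}$. To see this, take a regular $\pi$ in (M3). By \eqref{PPhi} and density, we get a second recursion for the $\Gamma_\beta$. After multiplication by $\La^\pi$ its coefficients are polynomials in the $\La^{\alpha_i}$, and the coefficient of $\Gamma_\beta$ has constant term $1-q^{-(\pi,\beta)}\ne0$. Thus
$$\Xi(X,\La):=\Psi(X)\,\Phi(X,\La)$$
is a power series in both of its variables.

\begin{proposition}\label{dual}
For $\lambda,\nu\in P^+$, the coefficient of $x^\nu$ in $P_\lambda\,\Delta(X)\,\Xi(X,\La_\nu^{-1})$ is $\delta_{\lambda\nu}$.
\end{proposition}
\pf
Put $w=\Delta(X)\Psi(X)$. We claim that $A_\omega w=t^{2\htt\omega}\,T_\omega(A_{-\omega}w)$. Let $\alpha\in\Sigma_+$, and suppose $n=(\omega,\alpha^\vee)\geq0$. The factors of $A_\omega w$ and of $T_\omega(A_{-\omega}w)$ which involve $X^\alpha$ are $t^{n/2}$ and $t^{-n/2}$, respectively, times
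$$\frac{(X^\alpha;q_\alpha)_\infty\,(t^{-1}q_\alpha^{1-n}X^\alpha;q_\alpha)_\infty}{(tX^\alpha;q_\alpha)_\infty\,(q_\alpha^{1-n}X^\alpha;q_\alpha)_\infty}.$$
Their ratio is $t^n$. Replacing $\omega$ by $-\omega$ shows that this is also true for $n<0$, and the claim follows from \eqref{heights}.

Since $[x^0]$ is invariant under $T_\omega$, the claim gives
$$[x^\nu]\,(Mf)\,w\,g=[x^\nu]\,f\,w\,M(\La_\nu^{-1})g$$
for $f\in\bK[P]$ and any power series $g$ in $X$. Take $f=P_\lambda$ and $g=\Phi(X,\La_\nu^{-1})$. We find that the coefficient in the proposition vanishes unless $\varepsilon(\La_\lambda)=\varepsilon(\La_\nu)$, which forces $\htt\lambda=\htt\nu$. It also vanishes unless $\lambda-\nu\in Q^+$. For $\lambda=\nu$ it is $1$. \qed

\vspace{1.5mm}
\noindent{\bf Remark:} At $q=0$ this is the coefficient extraction for Hall-Littlewood functions of Viswanath \cite[Proposition 2]{vis}, which adapts an argument of Macdonald \cite{macformal}. In \cite{vis} its affine version is combined with the case $\lambda=\nu=0$ of the Macdonald-Mehta identity. Below we combine proposition \ref{dual} with the general case.

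\subsection{}
For $t$ a negative power of $q$, the next identity is a formal version of a theorem of Chalykh and Etingof \cite{ce}; see also \cite{lns} for type $A$. We need it with $t$ free.

\begin{proposition}\label{gauss}
We have
\beq\label{I}
\Xi(X,\La)=\sum_{\mu\in Q^+}q^{\mu^2/2}(X\La)^\mu\,[Y^\mu]\,\frac{\Delta(Y)}{\Psi(Y)}\,\Xi(Y,X)\,\Xi(Y,\La).
\eeq
\end{proposition}
\pf
On both sides the coefficients of the powers of $X$ are rational in $\La$. It is therefore enough to take $\La=\La_\lambda$ with $\lambda\in P^+$. We compute the coefficient of $P_\nu$ in $\theta P_\lambda$ in two ways. Put $Z=\La_\nu^{-1}$. By (M4) and \eqref{PPhi}, this coefficient is
$$q^{(\lambda^2+\nu^2)/2}\,t^{\htt\lambda}P_\lambda(\La_\nu)\Psi(Z)=q^{(\nu-\lambda)^2/2}\,\Xi(Z,\La_\lambda).$$
On the other hand, write $m_\eta=\sum_\nu b_{\eta\nu}P_\nu$, and expand $\theta P_\lambda$ in orbit sums. Since $(Z\La_\lambda)^\mu=q^{(\nu-\lambda,\mu)}$, comparison gives
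\beq\label{twoways}
\Xi(Z,\La_\lambda)=\sum_{\mu\in Q^+}q^{\mu^2/2}(Z\La_\lambda)^\mu\sum_{\substack{\beta+\beta'=\mu\\ \nu+\beta\in P^+}}b_{\nu+\beta,\nu}\,\Gamma_{\beta'}(\La_\lambda),
\eeq
where $\beta,\beta'\in Q^+$. By (M1), the inner sums have valuation at least $0$.

Choose $\sigma\in P^+$ with $(\sigma,\alpha_i)=6$ for all $i$. Fix $\nu_0\in P^+$ and an integer $r$, and take $\nu=\nu_0+n\sigma$ with $n$ large. If $\htt\beta\le r$, then $\nu+\beta$ is dominant, and it is the only element of its orbit in $\nu+Q^+$. Proposition \ref{dual} then shows that
$$b_{\nu+\beta,\nu}=[Y^\beta]\,\Delta(Y)\,\Xi(Y,Z).$$
So the terms of \eqref{twoways} with $\htt\mu\le r$ are the corresponding terms of \eqref{I} at $X=Z$.

Let $H(X)$ be the left side of \eqref{I} minus the terms on the right with $\htt\mu\le r$. It is a power series which converges near $X=0$. By \eqref{twoways}, the valuation of $H(Z)$ is at least $6n(r+1)-O(1)$ as $n\to\infty$. But $Z$ is obtained from $\La_{\nu_0}^{-1}$ by multiplying each coordinate by $q^{6n}$. It follows that the homogeneous components of $H$ of degree at most $r$ vanish at $\La_{\nu_0}^{-1}$. By density they vanish identically. Since $r$ is arbitrary, \eqref{I} follows. \qed

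The symmetry in the next corollary is the known self-duality of $\Phi$ \cite{stokman}.

\begin{corollary}\label{ring}
We have $\Xi(X,\La)=\Xi(\La,X)$. The coefficients of $\Xi$ and $\Phi$, as series in $X$, lie in the ring obtained from $\mathbb A[\La^{\alpha_i}]$ by inverting the elements $1-q^{\mu^2/2}\La^\mu$, $0\ne\mu\in Q^+$.
\end{corollary}
\pf
The right side of \eqref{I} is symmetric. Write $\Xi=\sum\Xi_\beta(\La)X^\beta$. Since $\Xi_0=1$, symmetry gives $\Xi_\beta(0)=0$ for $\beta\ne0$. The coefficient of $X^\beta$ in \eqref{I} therefore expresses $(1-q^{\beta^2/2}\La^\beta)\,\Xi_\beta(\La)$ as a polynomial, over $\mathbb A[\La^{\alpha_i}]$, in the $\Xi_{\beta'}$ with $\htt\beta'<\htt\beta$ and their Taylor coefficients. Now use induction. \qed

In particular, these coefficients are power series in $q$ over $\bZ[t^{\pm1},\La^{\alpha_i}]$. Using the symmetry, we can also rewrite \eqref{I} as
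\beq\label{II}
\Phi(X,\La)=\sum_{\mu\in Q^+}q^{\mu^2/2}(X\La)^\mu\,[Y^\mu]\,\Delta(Y)\,\Phi(X,Y)\,\Phi(Y,\La).
\eeq

\section{The main theorem}\label{mainsec}

\begin{theorem}\label{main}
Let $R$ be a complete regular local ring of dimension two whose residue field has $t$ elements. Let $L_1,L_2$ be regular branches meeting transversally. Then
$$\cZ_R(L_1;X)=\Psi(X),\qquad \cZ_R(L_1,L_2;X,\La)=\Psi(X)\,\Phi(X,\La).$$
\end{theorem}
\pf
We prove the second formula modulo $q^n$ by induction on $n$, for all $R$, $L_1$, $L_2$ at once. There is nothing to prove for $n=0$. Suppose it holds modulo $q^n$. The substitution $\La=\La_0$ forgets the branch $L_2$, and $\Phi(X,\La_0)=P_0=1$. By corollary \ref{ring}, this substitution commutes with expansion in $q$. So the first formula holds modulo $q^n$, for every regular branch.

Now apply proposition \ref{recursion} to $L_1,L_2$. Their strict transforms meet $E$ transversally at two distinct rational points. Modulo $q^n$, the factors $\cZ_p$ at these points are $\Xi(Y,X)$ and $\Xi(Y,\La)$. Every other $\cZ_p$ is, modulo $q^n$, the series $\Psi(Y)$ with $q,t,Y$ raised to the power $\deg p$. By \eqref{zeta}, the product of $1-z^{\deg p}$ over these other points is $(1-tz)/(1-z)$. Together with the product over $\alpha$ in proposition \ref{recursion}, they contribute
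\beq\label{euler}
\prod_{\alpha\in\Sigma_+}\frac{1-Y^\alpha}{1-tY^\alpha}\,\frac{(q_\alpha Y^\alpha;q_\alpha)_\infty}{(tq_\alpha Y^\alpha;q_\alpha)_\infty}\cdot\frac1{\Psi(Y)}=\frac{\Delta(Y)}{\Psi(Y)} .
\eeq
Also $t^{-2\htt\mu}\tilde X^\mu\tilde\La^\mu=(X\La)^\mu$. For $\mu\ne0$ we have $\mu^2/2\ge1$, so the $\mu$th terms of proposition \ref{recursion} and of \eqref{I} agree modulo $q^{n+1}$. The terms with $\mu=0$ are both $1$, since $\kappa_E(a_p)=0$ forces $a_p$ to be trivial by \eqref{kappa}. This completes the induction. \qed

The factors $\cZ_p$ at the points away from the $\hat D_j$ are now known. By \eqref{euler}, proposition \ref{recursion} becomes:

\begin{corollary}\label{finite}
With $p$ running over the points where some $\hat D_j$ meets $E$,
$$\cZ_R(D_1,\dots,D_s)=\sum_{\mu\in Q^+}q^{\mu^2/2}\,t^{-2\htt\mu}\prod_j\tilde X_j^{m_j\mu}\;[Y^\mu]\,\Delta(Y)\Psi(Y)\prod_p\frac{\cZ_p}{\Psi(Y)}.$$
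\end{corollary}

\section{DAHA-Jones polynomials of algebraic knots}\label{knotsec}

\subsection{}
We first recall the construction of \cite{chjones,cd}. The spherical double affine Hecke algebra acts on $\bK[P]^W$ by difference operators $\sum_{\omega\in P}a_\omega T_\omega$. The sums are finite, and the denominators of the rational functions $a_\omega$ are products of factors $1-q^nx^\alpha$. The algebra $\mathcal S$ of these operators contains the multiplications by elements of $\bK[P]^W$. By \cite[Chapter 3]{chbook}, it has automorphisms
$$\tau_+\Big(\sum a_\omega T_\omega\Big)=\sum a_\omega\,q^{\omega^2/2}x^\omega\,T_\omega,\qquad\tau_-(A)=\nabla A\nabla^{-1},$$
where $\nabla P_\eta=q^{\eta^2/2}\,t^{\htt\eta}P_\eta$. For coprime positive integers $r,s$, define $\gamma_{1,1}=\tau_-$ and
$$\gamma_{r,s}=\tau_-\gamma_{r,s-r}\quad(r<s),\qquad\gamma_{r,s}=\tau_+\gamma_{r-s,s}\quad(r>s).$$
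Let $\mathbf p=((r_1,s_1),\dots,(r_\ell,s_\ell))$ be a sequence of such pairs, and let $\mathbf p'$ be the sequence with the first pair omitted. For $\lambda\in P^+$, put
$$F^\emptyset_\lambda:=P_\lambda,\qquad F_\lambda^{\mathbf p}:=\gamma_{r_1,s_1}(F_\lambda^{\mathbf p'})\cdot1\ \in\bK[P]^W.$$
The {\em DAHA-Jones polynomial} of color $\lambda$ of the knot with Newton pairs $\mathbf p$ is $F_\lambda^{\mathbf p}(\La_0)/P_\lambda(\La_0)$, taken up to a monomial in $q$ and $t$. Our convention differs from that of \cite{cd} by the substitution $(q,t)\mapsto(q^{-1},t^{-1})$.

\subsection{}
Let $L$ be a regular branch and $D\ne L$ any branch. We write $D\cdot L$ for the valuation in $\cO_D$ of an equation of $L$. We define Newton pairs in a way that makes sense for every $R$.

If $D\cdot L=1$, the sequence is empty. Otherwise put $L_1=L$, and choose a regular branch $L_2\ne D$ transversal to $L_1$. Let $n_i=D\cdot L_i$, and let $(r_1,s_1)$ be the coprime pair proportional to $(n_1,n_2)$. The multiplicity of $D$ is $m=\min(n_1,n_2)$. Blow up the closed point. There are three cases.
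\begin{enumerate}
\item[(a)] If $n_1<n_2$, then $\hat D$ passes through $E\cap\hat L_2$. Continue with the triple $(E,\hat L_2,\hat D)$, whose intersection numbers are $(n_1,n_2-n_1)$.
\item[(b)] If $n_1>n_2$, then $\hat D$ passes through $\hat L_1\cap E$. Continue with $(\hat L_1,E,\hat D)$, whose intersection numbers are $(n_1-n_2,n_2)$.
\item[(c)] If $n_1=n_2$, then $\hat D$ meets $E$ at a third point. The remaining Newton pairs are those of $(E,\hat D)$.
\end{enumerate}
The process ends, since $D$ becomes regular after finitely many blow-ups. We call the result a {\em sequence of Newton pairs} of $(L,D)$. If $D$ has a Puiseux expansion, suitable choices of the branches $L_2$ give the usual Newton pairs.

Below, $\doteq$ denotes equality up to a monomial in $q$ and $t$.

\begin{theorem}\label{knots}
Let $\mathbf p$ be a sequence of Newton pairs of $(L,D)$, and let $n=D\cdot L$. Then
$$\cZ_R(L,D;X,C)=\Psi(X)\,J_{\mathbf p}(X,C),$$
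where $J_{\mathbf p}$ is a power series in $X$ whose coefficients are rational functions of $q,t,C$ depending only on $\Sigma$ and $\mathbf p$. For every $\lambda\in P^+$, these coefficients are regular at $C=\La_\lambda$, and
$$x^{n\lambda}\,J_{\mathbf p}(X,\La_\lambda)\doteq F_\lambda^{\mathbf p}.$$
\end{theorem}

The proof uses a formula for $\nabla$.

\begin{lemma}\label{nabla}
Let $\zeta\in P$, and let $f(X)$ be a polynomial in the $X^{\alpha_i}$ such that $x^\zeta f(X)$ is $W$-invariant. Then
$$\nabla(x^\zeta f)=q^{\zeta^2/2}t^{\htt\zeta}x^\zeta\sum_{\mu\in Q^+}q^{\mu^2/2}(X\La_\zeta)^\mu\,[Y^\mu]\,\Delta(Y)\Phi(X,Y)f(Y).$$
\end{lemma}
\pf
The total factor in front of $[Y^\mu]$ is $q^{(\zeta-\mu)^2/2}t^{\htt(\zeta-\mu)}x^{\zeta-\mu}$. So the right side depends only on $x^\zeta f$, and it does so linearly. We may therefore assume $x^\zeta f=P_\zeta$, in which case the lemma is \eqref{II} at $\La=\La_\zeta$. \qed

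\vspace{1.5mm}
\noindent{\em Proof of theorem \ref{knots}:}
We use induction on the number of blow-ups in the process above. If $\mathbf p$ is empty, then $D$ is regular and transversal to $L$. Theorem \ref{main} gives $J_\emptyset=\Phi$, and the assertions follow from \eqref{PPhi}.

For a triple occurring in the process, put
$$K(X,\La):=\cZ_R(L_1,L_2,D;X,\La,C)/\Psi(X).$$
For the first triple, $J_{\mathbf p}=K(X,\La_0)$. Corollary \ref{finite} and theorem \ref{main} give
\beq\label{Krec}
K(X,\La)=\sum_{\mu\in Q^+}q^{\mu^2/2}(X\La)^\mu\,\tilde C^{m\mu}\,[Y^\mu]\,\Delta(Y)K_1(X,Y)K_2(Y,\La).
\eeq
Here, with $K'$ denoting the series of the next triple, $(K_1,K_2)$ is $(\Phi,K')$ in case (a) and $(K',\Phi)$ in case (b). In case (c), $K_1=\Phi$ and $K_2=J_{\mathbf p'}(Y,C)\Phi(Y,\La)$.

Consider the ring obtained from $\mathbb A[\La^{\alpha_i},C^{\alpha_i}]$ by inverting the elements $1-q^{\mu^2/2}Z^\mu$, for $Z\in\{\La,\La_0,C\}$ and $0\neq\mu\in Q^+$. It is stable under taking Taylor coefficients in $\La$ and under setting $\La=\La_0$. Its elements can be evaluated at $\La=\La_\eta$ and $C=\La_\lambda$. Each coefficient of a power of $X$ in \eqref{Krec} is a finite sum. By corollary \ref{ring} and induction, \eqref{Krec} therefore defines $K$ and $J_{\mathbf p}$ as series over this ring, depending only on the Newton pairs. This proves the rationality and regularity assertions.

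Now let $t$ be an indeterminate, and set $C=\La_\lambda$, so that $\tilde C^\mu=q^{-(\lambda,\mu)}$. Let $(r,s)$ be the coprime pair proportional to $(n_1,n_2)$, and let $A=\gamma_{r,s}(F_\lambda^{\mathbf p'})\in\mathcal S$. We claim that
\beq\label{claim}
AP_\eta\doteq q^{n_2(\lambda,\eta)}\,x^{\eta+n_1\lambda}\,K(X,\La_\eta)\qquad(\eta\in P^+),
\eeq
with a monomial that does not depend on $\eta$. The theorem is the case $\eta=0$ of \eqref{claim} for the first triple.

In cases (a) and (c) we have $m=n_1$ and $A=\tau_-(A')$. Here $A'$ is the operator of the next triple in case (a), and is multiplication by $F_\lambda^{\mathbf p'}$ in case (c). Put $\zeta=\eta+m\lambda$. In both cases the induction hypothesis says that
$$A'P_\eta\doteq q^{(n_2-m)(\lambda,\eta)}\,x^\zeta K_2(X,\La_\eta).$$
Since $\La_\eta^\mu\,\tilde C^{m\mu}=\La_\zeta^\mu$, lemma \ref{nabla} and \eqref{Krec} give
$$\nabla A'P_\eta\doteq q^{(n_2-m)(\lambda,\eta)}\,q^{\zeta^2/2}t^{\htt\zeta}\,x^\zeta K(X,\La_\eta).$$
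Dividing by $q^{\eta^2/2}t^{\htt\eta}$, we get \eqref{claim}.

In case (b) we have $m=n_2$ and $A=\tau_+(A')$, where $A'=\sum a_\omega T_\omega$ is the operator of the next triple. By \eqref{PPhi} and the density of the $\La_\eta$, the induction hypothesis is equivalent to
\beq\label{kernel}
x^{(n_1-m)\lambda}K'(X,Y)\doteq\sum_\omega a_\omega\,\tilde Y^{m\lambda-\omega}\,T_\omega\Phi(X,Y),
\eeq
where $T_\omega$ acts on $X$. The sum in \eqref{Krec} may be extended to all $\mu\in P$, since the added terms vanish. Insert \eqref{kernel}, and in the term of $\omega$ write $\mu=\mu'+m\lambda-\omega$. Only $\mu'\in Q^+$ contribute, and
$$q^{\mu^2/2-m(\lambda,\mu)}X^{\mu'}=q^{(\omega^2-m^2\lambda^2)/2}\;q^{\mu'^2/2}\;T_\omega(X^{\mu'}).$$
By \eqref{II}, the sum over $\mu'$ produces $T_\omega\Phi(X,\La)$. Hence
$$x^{n_1\lambda}K(X,\La)\doteq\sum_\omega a_\omega\,q^{\omega^2/2}x^\omega\,\tilde\La^{m\lambda-\omega}\,T_\omega\Phi(X,\La).$$
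At $\La=\La_\eta$ this is \eqref{claim} for $\tau_+(A')$. \qed

\section{Complements}\label{compl}

\subsection{}
The specialization in theorem \ref{knots} can be made in the sum itself. Let $t=|k|$, and let $0<q<1$ satisfy $q^{-(\lambda,\alpha_i)}\le t$ for all $i$. Every denominator in the proof then has the form $1-z$ with $0<z<1$, so the expansions converge absolutely. Normalize $F_\lambda^{\mathbf p}$ to have leading term $x^{n\lambda}$. For each $\kappa\in Q^+$ we obtain a convergent sum of positive terms:
\beq\label{conv}
[x^{n\lambda-\kappa}]\;\Psi(X)F_\lambda^{\mathbf p}=t^{\htt\kappa}\sum_{\kappa_L(a)=\kappa}\wt(a)\,t^{-hd(a)}\,q^{d(a)-(\lambda,\kappa_D(a))}.
\eeq
For two transversal regular branches, this is a formula for the Macdonald polynomial $P_\lambda$.

\subsection{}
Let $G=SL_2$, so that $\Sigma=\{\pm\alpha\}$ and $h=2$. A nontrivial class $a$ is a pair of generators of an $\mathfrak m$-primary ideal $I$, taken modulo $SL_2(R)$. Each two-generated $I$ arises from $|(R/I)^\times|$ classes, all of weight $1$. By Noether's formula, $d(a)$ is the length of $R/I$. Also $\kappa_D(a)$ is $\alpha$ times the valuation of $I\cO_D$.

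Take $R=k[[u,v]]$, $L=\{u=0\}$, $D=\{v^2=u^3\}$ and $\lambda=\alpha/2$. The ideals with $\kappa_L=\alpha$ and colength $d$ are the $t^{d-1}$ ideals $(v-c_1u-\dots-c_{d-1}u^{d-1},\,u^d)$. Each arises from $(t-1)t^{d-1}$ classes. We have $\kappa_D=3\alpha$ if $d\geq2$ and $c_1=0$, and $\kappa_D=2\alpha$ otherwise. So for $\kappa=\alpha$, the right side of \eqref{conv} is
$$(1-t^{-1})\Big(\frac1q+\frac1{1-q}+\frac1{qt}\Big).$$
The coefficient of $X^\alpha$ in $\Psi$ is $(1-t^{-1})q/(1-q)$. Using $W$-invariance, we get
$$F_\lambda^{(2,3)}\doteq x^\alpha+x^{-\alpha}+(1-t^{-1})(1+q^{-1}+q^{-1}t^{-1}).$$
Its value at $x^\alpha=t^{-1}$ is $(1+t)(1+q^{-1}t^{-1}-q^{-1}t^{-2})$. Dividing by $P_\lambda(\La_0)$ and inverting $q$ and $t$, we recover the polynomial $1+qt-qt^2$ of the trefoil \cite{chjones}.

\end{document}
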